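\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\hc}{\widehat{c}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{Integrability indices of smooth functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We decide when the critical integrability index of a smooth function has to be rational. An irrational number $c$ is the index of a $C^\infty$ germ in $n$ real variables if and only if $n\geq 4$ and $0<c<\frac n2-\frac54$. The examples are flat perturbations of polynomials. The converse rests on a comparison of real and complex valuations on slices. We also obtain smooth phases of finite type with irrational oscillation index.
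\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a real function defined near the origin of $\R^n$, with $f(0)=0$. Its \emph{critical integrability index} is
$$
c(f)=\sup\{s\geq 0 \mid |f|^{-s}\text{ is integrable near }0\}.
$$
This number governs the volume of the sublevel sets of $f$. If $f$ is real analytic, it is also called the real log canonical threshold, and it is rational by resolution of singularities. See \cite{At}, \cite{AGV}, and \cite{CGP} for a proof by local methods.

Much less is known when $f$ is only smooth. In two variables, Greenblatt \cite{Gr} computed $c(f)$ from Newton polygons, so that it is rational and depends only on the Taylor series. Ikromov and M\"uller \cite{IM} treated the corresponding oscillatory integrals. In higher dimensions, Kamimoto and Nose \cite{KN1} extended the Newton polyhedron theory of Varchenko \cite{Va} to a class of nondegenerate smooth functions. They also showed that flat terms can obstruct the meromorphic continuation of local zeta functions \cite{KN2}. These results leave open whether the index of an arbitrary smooth function of $n\geq3$ variables is rational. We answer this question in every dimension.

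We fix some terminology. A \emph{smooth germ} is a real $C^\infty$ germ $f$ at $0\in\R^n$ with $f(0)=0$. It has \emph{finite type} if its Taylor series $\widehat f$ is nonzero. Its \emph{formal index} is the decreasing limit
$$
\hc(f)=\lim_{N\to\infty}c\big(|f|+|x|^N\big).
$$
The formal index depends only on $\widehat f$ and satisfies $c(f)\leq\hc(f)$. It is an infimum over valuations with formally real residue field, and it is always rational (see Proposition \ref{prop:formal}).

We first show that rationality of $c(f)$ fails from dimension four on.

\begin{thm}[=Theorem \ref{thm:exist}]
Let $n\geq4$. Every real number $c$ with $0<c\leq\frac n2-\frac54$ is the index of a smooth germ in $n$ variables whose Taylor series is a nonzero polynomial.
\end{thm}

For instance, the germ
$$
\big(x_1^2+x_2^2+x_3^2-e^{-1/y^2}\big)^2+e^{-2\sqrt2/y^2}
$$
has index $\frac12+\frac{\sqrt2}{8}$. The small sphere of near zeros is the mechanism behind Varchenko's counterexample to the semicontinuity of the oscillation index \cite{Va}; see also \cite{PSS}. We let the radius of the sphere and the value of the function on it be flat functions of one more variable. The index then records the ratio of their logarithms.

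Our main result says that irrational indices occur nowhere else.

\begin{thm}[=Theorem \ref{thm:rational}]
Let $f$ be a smooth germ in $n$ variables. Assume that $n\leq3$ or that $c(f)>\frac n2-\frac54$. Then $c(f)=\hc(f)$ or $c(f)=1$. In particular, $c(f)$ is rational.
\end{thm}

\begin{cor}
An irrational number $c$ is the index of a smooth germ in $n$ variables if and only if $n\geq4$ and $0<c<\frac n2-\frac54$.
\end{cor}

Smooth functions do not admit resolution of singularities in general, so we work with the Taylor polynomials of $f$ on hyperplanes near the origin. Suppose that $c(f)<\hc(f)$. Using the parametrization lemma of Yomdin and Gromov \cite{Yo}, \cite{Gro} and the semicontinuity theorem of Demailly and Koll\'ar \cite{DK}, we show that some of these polynomials are extremely close to polynomials with small \emph{complex} log canonical threshold. In at most three variables, such a threshold below $1$ is computed by a real valuation, unless there are three variables and the multiplicity is at least four (Proposition \ref{prop:compare}). This exception accounts for the constant $\frac54$. The stability theorems of Karpushkin \cite{Ka} and of Phong, Stein and Sturm \cite{PSS} are the closest precedents for this step.

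Finally, we consider oscillatory integrals. The oscillation index $\beta(f)$ of an analytic phase is rational whenever it is finite (see \cite{AGV}). This too fails for smooth phases.

\begin{thm}[=Theorem \ref{thm:osc}]
Let $n\geq4$, and let $\frac12<c<\frac n2-\frac54$ with $2c\notin\mathbb Z$. There is a nonnegative smooth germ $f$ of finite type in $n$ variables, with an isolated critical point, such that $\beta(f)=c$.
\end{thm}

\section{Real valuations}

We write $|x|$ for the maximum norm and $\|x\|$ for the Euclidean norm. The notation $a\lesssim b$ means $a\leq Cb$ for a constant $C$, and $a\asymp b$ means $a\lesssim b\lesssim a$. The maximal ideal of the origin is denoted by $\fm$. Our references for valuations, log resolutions and semialgebraic sets are \cite{JM}, \cite{KM} and \cite{BCR}.

\medskip
\textbf{Sublevel sets.}
The index $c(G)$ makes sense for any continuous germ $G$. We use two elementary facts without further comment. If $s<c(G)$, then $\vol(U\cap\{|G|\leq\varepsilon\})\lesssim\varepsilon^s$ for some neighborhood $U$ of $0$. If $s>c(G)$, then for every neighborhood $U$ there are arbitrarily small $\varepsilon>0$ with $\vol(U\cap\{|G|\leq\varepsilon\})\geq\varepsilon^s$.

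\begin{lem}\label{lem:elem}
(1). Let $G\geq0$ be a continuous germ on $\R^k$ with $G(0)=0$, and let $z\in\R^j$ be new variables. Then $c(\|z\|^2+G)=\frac j2+c(G)$.\\
(2). If a smooth germ $f$ takes both signs in every neighborhood of $0$, then $c(f)\leq1$.
\end{lem}

\begin{proof}
(1). Consider the integral of $(\|z\|^2+G)^{-s}$ over a fixed ball in $\R^j$. It is bounded if $s<j/2$. It is comparable to $G^{j/2-s}$ if $s>j/2$ and $G$ is small.

(2). In any ball around $0$, choose a segment at whose ends $f$ has opposite signs. Every nearby parallel segment contains a zero of $f$. Since $f$ is Lipschitz, $|f|^{-1}$ is not integrable on any of these segments. Now apply Fubini's theorem.
\end{proof}

\textbf{Divisorial valuations.}
Let the ground field be $\R$ or $\C$. By a \emph{divisorial valuation} we mean $v=t\ord_E$, where $t>0$ is rational and $E$ is a prime divisor over $\mathbb A^n$ with centre the origin. Its log discrepancy is $A(v)=t(1+\ord_E(dx_1\wedge\cdots\wedge dx_n))$. These valuations correspond to the divisorial valuations of the formal power series ring which are centred at the closed point, and the correspondence preserves $A$ (see \cite[Sections 3 and 5]{JM}).

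A divisorial valuation over $\R$ is called \emph{real} if its residue field is formally real. By the Artin--Lang theorem, this means that the real points of $E$ are Zariski dense.

Let $\fa=(g_1,\ldots,g_l)\subset\R[x_1,\ldots,x_n]$ be $\fm$-primary, and put $c(\fa)=c(\sum|g_i|)$. Then
\begin{equation}\label{eq:real}
c(\fa)=\min_{v\text{ real}}\frac{A(v)}{v(\fa)}
\end{equation}
(cf. \cite{Sa}). Indeed, a change of variables near a general real point of $E$ gives $c(\fa)\leq A(v)/v(\fa)$. The same computation on a log resolution shows that equality holds for one of the components which have real points.

The complex threshold $\lct(\fa)$ is the supremum of those $s$ for which $(\sum|g_i|)^{-2s}$ is integrable near $0\in\C^n$. It is the minimum of $A(v)/v(\fa)$ over all components of a log resolution.

\begin{prop}\label{prop:formal}
The formal index $\hc(f)$ of a smooth germ $f$ is rational.
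\end{prop}

\begin{proof}
If $\widehat f=0$, then $\hc(f)=\lim n/N=0$. Assume that $\widehat f\neq0$. By Taylor's theorem and (\ref{eq:real}),
$$
\hc(f)=\inf_N c\big((\widehat f\,)+\fm^N\big)=\inf_{v\text{ real}}\frac{A(v)}{v(\widehat f\,)}.
$$
Let $Y\to\operatorname{Spec}\R[[x]]$ be a log resolution of $\widehat f\cdot\fm$, which exists by \cite{Hi}. Let $D_i$ be the components of the resulting normal crossing divisor, with log discrepancies $A_i$ and orders $N_i=\ord_{D_i}\widehat f$. Let $I$ be the set of indices $i$ such that $D_i$ contains an $\R$-rational closed point. We claim that $\hc(f)=\min_{i\in I}A_i/N_i$.

Let $v$ be real. Its centre on $Y$ is a subvariety of the closed fibre with formally real function field, so it contains an $\R$-rational point. Hence $v(D_i)=0$ for $i\notin I$. Since $A(v)\geq\sum A_iv(D_i)$ and $v(\widehat f\,)=\sum N_iv(D_i)$, we get $A(v)/v(\widehat f\,)\geq\min_{i\in I}A_i/N_i$.

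Conversely, take an $\R$-rational point of $D_i$. Choose regular parameters there which are adapted to the normal crossing divisor, the first one defining $D_i$. The monomial valuation $v_l$ with weights $(l,1,\ldots,1)$ is divisorial. It is real, because its residue field is purely transcendental over $\R$. Finally, $A(v_l)/v_l(\widehat f\,)\to A_i/N_i$ as $l\to\infty$.
\end{proof}

\textbf{Invariant valuations.}
A divisorial valuation over $\C$ is called \emph{invariant} if it is fixed by complex conjugation. The first part of the next lemma is the usual tie-breaking argument, carried out over $\R$.

\begin{lem}\label{lem:inv}
(1). For every $\fm$-primary ideal $\fa\subset\R[x_1,\ldots,x_d]$, there is an invariant divisorial valuation $v$ with $A(v)=\lct(\fa)\,v(\fa)$.\\
(2). If $d\leq2$, every invariant divisorial valuation restricts to a real one with the same log discrepancy.
\end{lem}

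\begin{proof}
Both statements are clear for $d=1$, so let $d\geq2$.

(1). Let $\pi:Y\to\mathbb A^d_\R$ be a log resolution of $\fa$ obtained by blowing up smooth centres over the origin. Let $E_i$ be the exceptional divisors. They are smooth and irreducible over $\R$. Write $A_i$ for their log discrepancies and $N_i=\ord_{E_i}\fa$.

Choose positive rational numbers $b_i$ such that $-\sum b_iE_i$ is $\pi$-ample and the ratios $b_i/A_i$ are distinct. For a small rational $t>0$, the ratio $A_i/(N_i+tb_i)$ attains its minimum $\mu$ at a single index $i_0$, and $A_{i_0}/N_{i_0}=\lct(\fa)$. Put
$$
\Delta=\sum_i\big(1-A_i+\mu(N_i+tb_i)\big)E_i .
$$
Then $-(K_Y+\Delta)$ is $\pi$-ample and $\pi_*\Delta=0$. Moreover, $E_{i_0}$ is the only component with coefficient at least $1$. By the connectedness theorem of Koll\'ar and Shokurov \cite[Theorem 5.48]{KM}, the complexification of $E_{i_0}$ is connected. Being smooth, it is irreducible, and it gives the required valuation.

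(2). A divisorial valuation on a smooth surface is reached by blowing up its successive centres. If the valuation is invariant, each centre is a real point. So the last exceptional curve is $\mathbb P^1_\R$.
\end{proof}

In three variables an invariant valuation need not be real. We can still replace it by a real one when the multiplicity is small.

\begin{prop}\label{prop:compare}
Let $P\in\R[x_1,\ldots,x_d]$ vanish at $0$, let $D\geq4$, and put $\fa=(P)+\fm^D$. Assume that $\lambda:=\lct(\fa)<1$.\\
(1). If $d\leq2$, or if $d=3$ and $\ord_0P\leq3$, then $c(\fa)\leq\lambda$.\\
(2). If $d=3$ and $\ord_0P\geq4$, then $c(\fa)\leq\frac34$.
\end{prop}

\begin{proof}
Part (2) holds because $\fa\subseteq\fm^4$. For $d\leq2$, part (1) follows from Lemma \ref{lem:inv} and (\ref{eq:real}).

Let $d=3$ and $m=\ord_0P\leq3$. Since $\lambda<1$, we have $m\in\{2,3\}$. Apply Weierstrass preparation in general real coordinates $(u_1,u_2,z)$, truncate the coefficients modulo $\fm^D$, and translate $z$ by a polynomial in $u$. We may then assume that
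$$
P=z^2+q\qquad\text{or}\qquad P=z^3+pz+q,
$$
where $p,q\in\R[u_1,u_2]$ and $P$ still has order $m$.

Take $v$ as in Lemma \ref{lem:inv}(1), and let $w$ be its restriction to $\C(u)$. Then $w$ is an invariant divisorial valuation of the plane, so its restriction to $\R(u)$ is real. Let $\alpha_1,\ldots,\alpha_m$ be the roots of $P$ in a splitting field $K$ over $\C(u)$, and extend $v$ to $K(z)$. Order the roots so that the numbers $r_i=v(z-\alpha_i)$ are nonincreasing. Since $P$ has order $m$, we have $v(\alpha_i)\geq v(\fm)$, and hence $r_i\geq v(\fm)$ for $i\leq m$. If $m=2$, we put $r_3=0$.

We first show that
\begin{equation}\label{eq:A}
A(v)\geq A(w)+r_1.
\end{equation}
Let $g_1$ be a local equation of the divisor of $w$, and let $g_2$ be a unit whose restriction to that divisor is nonconstant. Then $du_1\wedge du_2=g\,d\log g_1\wedge d\log g_2$ with $w(g)=A(w)$. As $\alpha_1$ is algebraic over $\C(u)$,
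$$
du_1\wedge du_2\wedge dz=g\cdot(z-\alpha_1)\,d\log g_1\wedge d\log g_2\wedge d\log(z-\alpha_1).
$$
For a top form $\omega$ and a valuation $t\ord_E$, the number $t(1+\ord_E\omega)$ is unchanged by a finite field extension, by the ramification formula. A wedge of logarithmic differentials has at most a simple pole. This proves (\ref{eq:A}).

We have $A(v)\leq\lambda v(P)=\lambda(r_1+r_2+r_3)$ and $A(v)\leq\lambda Dv(\fm)$. Since $\lambda<1$ and $r_1\geq r_2$, it follows from (\ref{eq:A}) that
\begin{equation}\label{eq:B}
A(w)+r_2\leq\lambda\min\{2r_2+r_3,\ Dv(\fm)\}.
\end{equation}

Next we find $\zeta\in\R(u)$ such that
\begin{equation}\label{eq:zeta}
v(\zeta-\alpha_i)\geq\min\{r_i,r_2\}\qquad(1\leq i\leq m).
\end{equation}
If $m=2$ or $r_2=r_3$, all differences of roots have value at least $r_2$. The roots sum to zero, so $\zeta=0$ works. Otherwise write $\alpha_1=\xi+\eta$, $\alpha_2=\xi-\eta$ and $\alpha_3=-2\xi$. Then $v(\eta)\geq r_2>r_3=v(\xi)$. Also $p=-3\xi^2-\eta^2$ and $q=2\xi(\xi^2-\eta^2)$. Put $\zeta=-3q/(2p)$. The element
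$$
\zeta-\xi=\frac{-4\xi\eta^2}{3\xi^2+\eta^2}
$$
has value $2v(\eta)-v(\xi)\geq r_2$, which gives (\ref{eq:zeta}).

Define a valuation on $\R(u,z)$ by
$$
v'\Big(\sum_j a_j(z-\zeta)^j\Big)=\min_j\{w(a_j)+jr_2\},\qquad a_j\in\R(u).
$$
We have $w(\zeta)\geq\min\{v(\alpha_1),r_2\}\geq v(\fm)$, so $v'(\fm)\geq v(\fm)>0$. The valuation $v'$ is monomial, with rational weights, in $z-\zeta$ and a local equation of the divisor of $w$. Hence it is divisorial and $A(v')=A(w)+r_2$. Its residue field is purely transcendental over that of $w|_{\R(u)}$, so it is real. By (\ref{eq:zeta}) we have $v'(P)\geq2r_2+r_3$. Now (\ref{eq:B}) gives $A(v')\leq\lambda v'(\fa)$, and we conclude by (\ref{eq:real}).
\end{proof}

\section{Irrational indices}

This section contains the examples. Put $a(y)=e^{-1/y^2}$ for $y\neq0$, and $a(0)=0$. Every positive power of $a$ is smooth and flat at $0$.

\begin{lem}\label{lem:example}
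Let $k\geq3$ and $m\geq2$ be integers, let $\theta>1$, and put
$$
\gamma=\frac1m\Big(1+\frac{k-2}{2\theta}\Big).
$$
If $m$ is odd, assume that $\gamma<1$. Then the smooth germ
$$
g_{k,m,\theta}(x,y)=\big(\|x\|^2-a(y)\big)^m+a(y)^{m\theta}
$$
on $\R^k\times\R$ has index $\gamma$.
\end{lem}

\begin{proof}
Note that $\frac1m<\gamma<\frac k{2m}$. It suffices to test exponents $s$ in this interval, with $s<1$ if $m$ is odd. Fix a small $\rho>0$, and write $b=a^\theta$. With the substitution $u=\|x\|^2-a$, the integral of $|g_{k,m,\theta}|^{-s}$ over $\|x\|<\rho$ is a constant multiple of
$$
\int_{-a}^{\rho^2-a}|u^m+b^m|^{-s}(u+a)^{\frac k2-1}\,du .
$$
Let $y\neq0$ be small, so that $b$ is much smaller than $a$.

On the part $|u|>a/2$, the integrand is $\lesssim|u|^{k/2-1-ms}$. This part is bounded uniformly in $y$, since $s<k/(2m)$.

On the part $|u|\leq a/2$ we have $u+a\asymp a$. The function $|t^m+1|^{-s}$ is integrable on $\R$. So the substitution $u=bt$ shows that this part is comparable to
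$$
a^{\frac k2-1}b^{1-ms}=a^{m\theta(\gamma-s)} .
$$
The last expression is integrable near $y=0$ exactly when $s\leq\gamma$.
\end{proof}

As $\theta$ runs over $(1,\infty)$, the number $\gamma$ runs over $(\frac1m,\frac k{2m})$. The Taylor series of $g_{k,m,\theta}$ is $\|x\|^{2m}$ for every $\theta$.

\begin{thm}\label{thm:exist}
Let $n\geq4$. Every real number $c$ with $0<c\leq\frac n2-\frac54$ is the index of a smooth germ in $n$ variables whose Taylor series is a nonzero polynomial.
\end{thm}

\begin{proof}
If $2c$ is an integer, take a sum of $2c$ squares of coordinates. If $c=\frac n2-\frac54$, take $\|z\|^2+\|x\|^4$ on $\R^{n-4}\times\R^3\times\R$. We exclude these cases from now on.

Suppose that $c<\frac12$, and put $m=\lfloor1/c\rfloor+1\geq3$. Then $\frac1m<c\leq\frac1{m-1}\leq\frac3{2m}$. Equality in both of the last two inequalities would force $c=\frac12$. Thus $\frac1m<c<\frac{n-1}{2m}$, and $g_{n-1,m,\theta}$ has index $c$ for a suitable $\theta$.

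Suppose that $c>\frac12$. Put $j=\lfloor2c\rfloor-1$ and $k=n-1-j$. Then $0\leq j\leq n-4$ and $\frac12<c-\frac j2<1$. If $k=3$, we also have $c-\frac j2<\frac34$. So $\frac12<c-\frac j2<\frac k4$ in all cases. Choose $\theta$ such that $g_{k,2,\theta}$ has index $c-\frac j2$. By Lemma \ref{lem:elem}(1), the germ
\begin{equation}\label{eq:f}
f(z,x,y)=\|z\|^2+\big(\|x\|^2-a(y)\big)^2+a(y)^{2\theta}
\end{equation}
on $\R^j\times\R^k\times\R$ has index $c$.
\end{proof}

\section{Rational indices}

\subsection{Reduction to four variables}

We now turn to the converse of Theorem \ref{thm:exist}.

\begin{thm}\label{thm:rational}
Let $f$ be a smooth germ in $n$ variables. Assume that $n\leq3$ or that $c(f)>\frac n2-\frac54$. Then $c(f)=\hc(f)$ or $c(f)=1$. In particular, $c(f)$ is rational.
\end{thm}

\begin{exa}
The second alternative is needed. The germ $x_1^2+x_2^2+x_3^2-a(y)$ on $\R^4$ has index $1$ and formal index $\frac32$.
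\end{exa}

We will deduce the theorem from the following statement.

\begin{prop}\label{prop:key}
Let $f$ be a smooth germ in $n\leq4$ variables with $c(f)<\min\{1,\hc(f)\}$. Then $n=4$ and $\hc(f)\leq\frac34$.
\end{prop}

Its proof requires three lemmas on families of polynomials.

\subsection{Sublevel sets of polynomials}

Fix integers $d\geq1$ and $D\geq4$. Let $\mathcal K$ be a closed ball in the space of real polynomials of degree at most $D$ in $h=(h_1,\ldots,h_d)$. For $P\in\mathcal K$ and $0<\varepsilon\leq1$, put
$$
F_P(h)=|P(h)|+|h|^D,\qquad S(P,\varepsilon)=\{h\in\R^d\mid F_P(h)\leq\varepsilon\}.
$$
Let $\fa_P=(P)+\fm^D$. If $P(0)\neq0$, we set $\lct(\fa_P)=\infty$.

The volume of $S(P,\varepsilon)$ need not be a semialgebraic function of $(P,\varepsilon)$. We use the following substitute.

\begin{defn}
For $r\geq1$, let $J_r(P,\varepsilon)$ be the supremum of $|\det\varphi'(0)|$ over all polynomial maps $\varphi:\R^d\to\R^d$ of degree at most $r$ with $\varphi([0,1]^d)\subseteq S(P,\varepsilon)$. It is zero if there is no such map.
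\end{defn}

The function $J_r$ is semialgebraic by the Tarski--Seidenberg theorem. By B\'ezout's theorem, a polynomial map $\varphi$ of degree at most $r$ has at most $r^d$ nondegenerate preimages of any point. The area formula and the equivalence of norms on polynomials of bounded degree therefore give
\begin{equation}\label{eq:area}
\vol\varphi([0,1]^d)\gtrsim|\det\varphi'(0)|,\qquad
\vol\varphi(\mathbb D^d)\gtrsim|\det\varphi'(0)|^2 .
\end{equation}
Here $\mathbb D^d\subset\C^d$ is the unit polydisc, and the constants depend only on $d$ and $r$.

\begin{lem}\label{lem:YG}
For every $\eta>0$ there are $r$ and $\varepsilon_0>0$ such that
$$
J_r(P,2\varepsilon)\geq\varepsilon^\eta\vol S(P,\varepsilon)
$$
for all $P\in\mathcal K$ and $0<\varepsilon<\varepsilon_0$.
\end{lem}

\begin{proof}
Choose $r$ with $2d/(r+1)<\eta$. We use the Yomdin--Gromov lemma (\cite{Yo}, \cite{Gro}; see \cite{Bu} for a proof). It states that a semialgebraic subset of $[-1,1]^d$ is the union of the images of at most $C$ maps $(0,1)^l\to\R^d$ of class $C^{r+1}$, with $l\leq d$, whose derivatives of order at most $r+1$ are bounded by $1$. The number $C$ depends only on $d$, $r$ and the number and degrees of the defining polynomials.

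Apply this to $S(P,\varepsilon)$, which we may assume to have positive volume. We obtain one such map $\psi$ with $l=d$, and a point $u$ with $|\det\psi'(u)|\gtrsim\vol S(P,\varepsilon)$.

Put $\delta=\varepsilon^{2/(r+1)}$, and assume that $\delta<\frac12$. For a suitable choice of signs, the map $t\mapsto\psi(u+\delta(\pm t_1,\ldots,\pm t_d))$ is defined on $[0,1]^d$. Its Taylor polynomial $\varphi$ of degree $r$ at $t=0$ differs from it by $O(\varepsilon^2)$. The functions $F_P$ are uniformly Lipschitz on $[-2,2]^d$, so $\varphi([0,1]^d)\subseteq S(P,2\varepsilon)$ for small $\varepsilon$. Finally, $|\det\varphi'(0)|\gtrsim\delta^d\vol S(P,\varepsilon)$.
\end{proof}

\begin{lem}\label{lem:limit}
Fix $r$ and a rational number $\sigma>0$. Put
$$
B=\{(P,\varepsilon)\in\mathcal K\times(0,1]\mid J_r(P,\varepsilon)\geq\varepsilon^\sigma\},\qquad
Z=\{P\mid(P,0)\in\overline B\}.
$$
Then $Z$ is compact and semialgebraic, and the following hold.\\
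(1). $\lct(\fa_Q)\leq\sigma$ for every $Q\in Z$.\\
(2). If $Z\neq\emptyset$, there is $\kappa>0$ such that $\dist(P,Z)\lesssim\varepsilon^\kappa$ on $B$.
\end{lem}

\begin{proof}
The first assertion is clear. Part (2) is the \L ojasiewicz inequality \cite[Section 2.6]{BCR} on the compact semialgebraic set $\overline B$.

To prove (1), suppose that $\lct(\fa_Q)>s>\sigma$. The functions $\log F_P$ are plurisubharmonic on $\C^d$, and they converge to $\log F_Q$ in $L^1_{\mathrm{loc}}$ as $P\to Q$. By \cite[Theorem 0.2]{DK}, $F_P^{-2s}$ then converges to $F_Q^{-2s}$ in $L^1(U)$ for some neighborhood $U$ of $0\in\C^d$. In particular, the integrals $\int_UF_P^{-2s}$ stay bounded.

Let $(P,\varepsilon)\in B$ tend to $(Q,0)$. Choose $\varphi$ as in the definition of $J_r$, with $|\det\varphi'(0)|\geq\varepsilon^\sigma/2$. On $[0,1]^d$ we have $|P\circ\varphi|\leq\varepsilon$ and $|\varphi|\leq\varepsilon^{1/D}$. These are polynomials of bounded degree, so the same bounds hold on $\mathbb D^d$ up to a constant. Thus $F_P\lesssim\varepsilon$ on $\varphi(\mathbb D^d)$, and $\varphi(\mathbb D^d)\subseteq U$ for small $\varepsilon$. By (\ref{eq:area}),
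$$
\int_UF_P^{-2s}\gtrsim\varepsilon^{2\sigma-2s}\longrightarrow\infty,
$$
which is a contradiction.
\end{proof}

Given positive numbers $y_N\to0$, we call a sequence \emph{negligible} if it is $O(y_N^l)$ for every $l$.

\begin{lem}\label{lem:descent}
Let $Z$ be a nonempty compact semialgebraic set in a Euclidean space, and let $e:Z\to(0,1]$ be a semialgebraic function. Assume that $\dist(P_N,Z)$ is negligible. Then, along a subsequence, there are $Q_N\in Z$ and a constant $C$ such that $|Q_N-P_N|$ is negligible and $e(Q_N)\geq y_N^C$.
\end{lem}

\begin{proof}
We use induction on $\dim Z$. Let $Q_N$ be a point of $Z$ nearest to $P_N$. Let $Z'\subset Z$ be the closure of the set where $e$ is discontinuous. It is compact and semialgebraic, and $\dim Z'<\dim Z$.

If $Z'$ is empty, then $e$ has a positive minimum and we are done. If $\dist(P_N,Z')$ is negligible along a subsequence, we apply the induction hypothesis to $Z'$.

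Otherwise there is $C_1$ such that $\dist(Q_N,Z')\geq y_N^{C_1}$ for all large $N$. The function $1/e$ is continuous and semialgebraic on $Z\setminus Z'$. Hence $1/e\lesssim\dist(\cdot,Z')^{-C_2}$ for some $C_2$, by \cite[Section 2.6]{BCR}. This gives the required bound.
\end{proof}

\subsection{Comparison with the formal index}

\begin{proof}[Proof of Proposition \ref{prop:key}]
For $n=1$, both $c(f)$ and $\hc(f)$ equal $1/\ord\widehat f$. So we may assume that $d:=n-1\in\{1,2,3\}$. Choose rational numbers $\sigma_0,\sigma$, a number $\eta>0$ and an integer $D\geq4$ such that
$$
c(f)<\sigma_0<\sigma_0+\frac dD+\eta<\sigma<\min\{1,\hc(f)\}.
$$
Take $\mathcal K$ large enough to contain the Taylor polynomials of degree $D$, at all points near $0$, of the restrictions of $f$ to the hyperplanes $x_i=\mathrm{const}$. Let $r$ be given by Lemma \ref{lem:YG}, and let $B$ and $Z$ be as in Lemma \ref{lem:limit}.

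\medskip
\emph{Step 1. We find Taylor polynomials of slices which are very close to $Z$.}
Fix a large integer $N$. Since $c(f)<\sigma_0$, there are arbitrarily small $\varepsilon$ for which
$$
\vol\{|x|\leq1/N,\ |f|\leq\varepsilon\}\geq\varepsilon^{\sigma_0}.
$$
On the part of this set where $|x|^N\leq\varepsilon$, we have $|f|+|x|^N\leq2\varepsilon$. This part has volume $O_N(\varepsilon^\sigma)$, because $c(|f|+|x|^N)\geq\hc(f)>\sigma$. Hence we can choose $\varepsilon=\varepsilon_N$ so that
$$
\vol\{\varepsilon^{1/N}\leq|x|\leq1/N,\ |f|\leq\varepsilon\}\geq\tfrac12\varepsilon^{\sigma_0}.
$$

One of the $2n$ cones $\{\pm x_i=|x|\}$ contains a proportion at least $1/(2n)$ of this set. After passing to a subsequence and relabelling the coordinates, we may write $x=(x',y)\in\R^d\times\R$ and assume that the cone is $\{|x'|\leq y\}$. By Fubini's theorem, there is $y_N\in[\varepsilon^{1/N},1/N]$ such that
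$$
T=\{x'\mid|x'|\leq y_N,\ |f(x',y_N)|\leq\varepsilon\}
$$
has volume at least $\varepsilon^{\sigma_0}/(4n)$.

In the rest of this step the constants do not depend on $N$. Some cube of side $\varepsilon^{1/D}$ meets $T$ in a set of volume $\gtrsim\varepsilon^{\sigma_0+d/D}$. Choose a point $x'_N$ of this set. Let $P_N\in\mathcal K$ be the Taylor polynomial of degree $D$ of $h\mapsto f(x'_N+h,y_N)$ at $h=0$. The remainder is $O(\varepsilon^{1+1/D})$ for $|h|\leq\varepsilon^{1/D}$. Therefore
$$
\vol S(P_N,3\varepsilon)\gtrsim\varepsilon^{\sigma_0+d/D}.
$$
By Lemma \ref{lem:YG}, $(P_N,6\varepsilon_N)\in B$ for large $N$. As $\varepsilon_N\to0$, the set $Z$ is nonempty. Lemma \ref{lem:limit}(2) gives
$$
\dist(P_N,Z)\lesssim\varepsilon_N^\kappa\leq y_N^{\kappa N}.
$$
Thus $\dist(P_N,Z)$ is negligible.

\medskip
\emph{Step 2. We obtain large sublevel sets at levels which are fixed powers of $y_N$.}
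Put $\tau_0=\sigma$ if $d\leq2$, and $\tau_0=\max\{\sigma,\frac34\}$ if $d=3$. By Lemma \ref{lem:limit}(1) and Proposition \ref{prop:compare}, we have $c(F_Q)=c(\fa_Q)\leq\tau_0$ for all $Q\in Z$.

Fix a rational number $\tau>\tau_0$. Apply Lemma \ref{lem:YG} with $(\tau-\tau_0)/3$ in place of $\eta$, and call the resulting degree $r'$. For each $Q\in Z$, the inequality
\begin{equation}\label{eq:J}
J_{r'}(Q,\varepsilon)\geq\varepsilon^\tau
\end{equation}
then holds for arbitrarily small $\varepsilon$. It is a semialgebraic condition on $\varepsilon$, so it holds for all small $\varepsilon$. Let $e(Q)\in(0,1]$ be the largest number such that (\ref{eq:J}) holds for $0<\varepsilon<e(Q)$. The function $e$ is semialgebraic. By Lemma \ref{lem:descent}, we may assume that there are $Q_N\in Z$ with $|Q_N-P_N|$ negligible and $e(Q_N)\geq y_N^C$.

Fix an integer $M>\max\{C,D\}$. By (\ref{eq:J}), there is a polynomial map $\varphi_N$ of degree at most $r'$ with
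$$
\varphi_N([0,1]^d)\subseteq S(Q_N,y_N^M),\qquad|\det\varphi_N'(0)|\geq\tfrac12y_N^{M\tau}.
$$
For $h\in S(Q_N,y_N^M)$ and large $N$, we have $|h|\leq y_N$ and
$$
|f(x'_N+h,y_N)|\leq|Q_N(h)|+O(|Q_N-P_N|)+O(|h|^{D+1})\leq2y_N^M .
$$

\medskip
\emph{Step 3. We pass from the sequence $y_N$ to an interval.}
Let $f_M$ be the Taylor polynomial of degree $M$ of $f$ at the origin. Let $\mathcal Y$ be the set of $y\in(0,1)$ for which there is a polynomial map $\varphi$ of degree at most $r'$ such that $|\det\varphi'(0)|\geq\frac12y^{M\tau}$ and
$$
|\varphi(t)|\leq2y,\qquad|f_M(\varphi(t),y)|\leq3y^M\qquad\text{for all }t\in[0,1]^d.
$$
The set $\mathcal Y$ is semialgebraic. The maps $x'_N+\varphi_N$ show that it contains $y_N$ for large $N$. Hence it contains an interval $(0,y_0)$.

By (\ref{eq:area}), for each small $y>0$ there is then a subset of $\{|x'|\leq2y\}$, of volume $\gtrsim y^{M\tau}$, on which $|f(x',y)|+|(x',y)|^M\lesssim y^M$. So for any neighborhood $U$ of $0$, there is $y_1>0$ such that
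$$
\int_U\big(|f|+|x|^M\big)^{-s}\,dx\gtrsim\int_0^{y_1}y^{M(\tau-s)}\,dy .
$$
The right side diverges for $s\geq\tau+\frac1M$. Therefore $\hc(f)\leq\tau+\frac1M$.

Letting $M\to\infty$ and then $\tau\to\tau_0$, we get $\hc(f)\leq\tau_0$. Since $\hc(f)>\sigma$, this forces $d=3$ and $\hc(f)\leq\frac34$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
By Proposition \ref{prop:formal}, it suffices to prove that $c(f)=\hc(f)$ when $c(f)\neq1$.

Suppose that $c(f)<1$. The hypothesis then says that $n\leq3$, or that $n=4$ and $c(f)>\frac34$. In both cases Proposition \ref{prop:key} excludes $c(f)<\hc(f)$.

Suppose that $c(f)>1$. By Lemma \ref{lem:elem}(2), we may assume that $f\geq0$. By the Morse lemma with parameters, there are smooth coordinates $(z,x)\in\R^{n-k}\times\R^k$ in which
$$
f=\|z\|^2+g(x),
$$
where $g$ has vanishing $2$-jet. Both indices are invariant under changes of coordinates. If $k=0$, they equal $n/2$, so let $k\geq1$. By Lemma \ref{lem:elem}(1), applied to $g$ and to $g+|x|^N$,
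$$
c(f)=\frac{n-k}2+c(g),\qquad\hc(f)=\frac{n-k}2+\hc(g).
$$
Since $g\geq0$, its $3$-jet vanishes as well. Hence $c(g)\leq\hc(g)\leq\frac k4$.

If $n\leq3$, then $k\leq3$. Otherwise the hypothesis gives $\frac k2-\frac54<c(g)\leq\frac k4$. So either $k\leq3$, or $k=4$ and $c(g)>\frac34$. In all cases $\hc(g)\leq1$, and Proposition \ref{prop:key} gives $c(g)=\hc(g)$.
\end{proof}

\section{Application to oscillatory integrals}

\begin{defn}
The \emph{oscillation index} $\beta(f)$ of a smooth germ $f$ is the supremum of the numbers $\beta\geq0$ with the following property. There is a neighborhood $U$ of $0$ such that, for every $\psi\in C_c^\infty(U)$,
$$
I_\psi(\lambda):=\int e^{i\lambda f}\psi\,dx=O(|\lambda|^{-\beta})\qquad\text{as }\lambda\to\pm\infty .
$$
\end{defn}

\begin{thm}\label{thm:osc}
Let $n\geq4$, and let $\frac12<c<\frac n2-\frac54$ with $2c\notin\mathbb Z$. There is a nonnegative smooth germ $f$ of finite type in $n$ variables, with an isolated critical point, such that $\beta(f)=c$.
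\end{thm}

\begin{proof}
Let $f$ be the germ (\ref{eq:f}), so that $c(f)=c$. Consider the vector field
$$
X=\sum_iz_i\partial_{z_i}+\frac12\sum_ix_i\partial_{x_i}+\frac{y^3}2\partial_y .
$$
Since $Xa=a$, for every $l\geq1$ we have
$$
X^lf=2^l\|z\|^2+2^l(\|x\|^2-a)^2+(2\theta)^la^{2\theta}\asymp f.
$$
The function $f$ vanishes only at the origin, so the origin is its only critical point.

We first prove that $\beta(f)\geq c$. Let $0<s<c$, and let $\psi$ be supported in a neighborhood on which $f^{-s}$ is integrable. Take $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$. The contribution of $\chi(\lambda f)\psi$ to $I_\psi(\lambda)$ is $O(|\lambda|^{-s})$, by the sublevel set bound.

In the remaining integral, we integrate by parts $l\geq s$ times along $X$. Each step replaces the amplitude $\omega$ by
$$
\frac i\lambda\,(X+\operatorname{div}X)\Big(\frac{\omega}{Xf}\Big).
$$
All iterated $X$-derivatives of $(1-\chi(\lambda f))\psi$ and of $\operatorname{div}X$ are bounded uniformly in $\lambda$. Those of $1/Xf$ are $O(1/f)$. So the final amplitude is $O(|\lambda f|^{-l})$, and it is supported where $|\lambda f|\gtrsim1$. It is therefore $O(|\lambda f|^{-s})$, and its integral is $O(|\lambda|^{-s})$.

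Conversely, assume that $I_\psi(\lambda)=O(|\lambda|^{-\beta})$ for some $\psi\geq0$ with $\psi(0)>0$. Since $f\geq0$, the function $L(\zeta)=\int e^{-\zeta f}\psi\,dx$ is holomorphic and bounded for $\operatorname{Re}\zeta\geq0$. The product $(1+\zeta)^\beta L(\zeta)$ has polynomial growth and is bounded on the imaginary axis. By the Phragm\'en--Lindel\"of principle, it is bounded on the whole half-plane. Taking $\zeta=1/\varepsilon$ gives
$$
\int_{\{f\leq\varepsilon\}}\psi\,dx\lesssim\varepsilon^\beta .
$$
Hence $\beta\leq c(f)=c$.
\end{proof}

\begin{rem}
For an analytic phase, $I_\psi(\lambda)$ has an asymptotic expansion in terms $\lambda^{-\alpha}(\log\lambda)^l$, where $\alpha$ runs over finitely many arithmetic progressions of rational numbers independent of $\psi$ (see \cite{AGV}). For irrational $c$, the phases in Theorem \ref{thm:osc} admit no such expansion. Unlike the range for the integrability index, the range of $c$ in Theorem \ref{thm:osc} is not claimed to be optimal.
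\end{rem}

\end{document}
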